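# A bound for the Picard lattice of a surface over a number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Néron–Severi group of a smooth projective surface over a number field is generated by classes whose intersection numbers are at most a fixed power of the height of its equations. The exponent depends only on the family containing the surface. The same bound holds for the number of transcendental Brauer classes that extend to an integral model. The results are unconditional, and they bound the generators of the lattice of integer relations between the holomorphic periods of an arbitrary surface.

## 1. Introduction

Let $f\in\mathbb Z[w,x,y,z]$ be a form of degree $d$ defining a smooth complex surface $X_f$, with hyperplane class $H$. By the Lefschetz $(1,1)$-theorem, the Picard group of $X_f$ consists of the classes $\gamma\in H^2(X_f,\mathbb Z)$ whose holomorphic periods all vanish. It can therefore be guessed by lattice reduction from approximate periods (Lairez and Sertöz 2019).

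To turn the guess into a proof, one must know that the relations found are exact and that none has been missed. Lairez and Sertöz (2023) settle the first point for quartics with a separation bound. Such a bound treats one class at a time, so it cannot exclude a relation with enormous coefficients. We give the bound needed for the second point, in every degree. If $\|f\|$ is the largest absolute value of a coefficient of $f$, then

$$\boxed{\ \operatorname{Pic}(X_f)\text{ is generated by classes }\gamma\text{ with }\ |\gamma\cdot H|,\ |\gamma\cdot\gamma|\le(2\|f\|)^{c(d)}.\ }\tag{1}$$

Theorem 8 proves this for any family of surfaces and any number field, together with a bound for Brauer groups. As an application, the geometric Mordell–Weil group of a nonconstant elliptic curve over $\mathbb Q(t)$ has generators of height polynomial in the coefficients of its equation (Corollary 10).

For abelian varieties, stronger bounds follow from the period theorem of Masser and Wüstholz (1993, 1994); see also Gaudron and Rémond (2014). They carry over to surfaces governed by an abelian variety, such as Kummer surfaces (Cantoral-Farfán et al. 2018). For a general surface, the algorithm of Poonen, Testa and van Luijk (2015) computes the Néron–Severi group assuming the Tate conjecture, and it gives no a priori bound on generators. We know of no earlier bound for quintics or for elliptic surfaces.

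The proof uses a Lefschetz pencil to turn fractions of divisor classes, and Brauer classes, into torsors under an abelian scheme over an open subset of $\mathbb P^1$. Among sufficiently many such torsors, two differ by a torsor with a holomorphic section of very slow growth (§2). We want to deduce that this torsor has a small algebraic multisection.

The difficulty is that the holomorphic section $\nu$ passes through no known algebraic point. However, at $t=0$ the pair $(\nu(t),\nu(2t))$ passes through an algebraic subvariety, the diagonal. If there is no small multisection, jets along the whole diagonal can be interpolated (§3). A positive proportion of the resulting determinant then detects the slow section, which contradicts the product formula (§4).

The framework is that of interpolation determinants (Laurent 1991) and of the slope method (Bost 2001). The closest precedents are the proofs of isogeny theorems through formal groups by Chudnovsky and Chudnovsky (1985) and Graftieaux (2001). The passage from a zero estimate to ampleness and interpolation follows Faltings (1991) and Fischler and Nakamaye (2014).

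## 2. Torsors and their analytic sections

### 2.1. A family of abelian schemes

Let $S$ be an integral closed subscheme of an affine space over $\mathbb Q$. Let $q_1\in\mathcal O(S)[t]$ be monic and nonconstant, with invertible discriminant and constant term. Let $J$ be an abelian scheme of relative dimension $g\ge1$ over $U_1=\{q_1\neq0\}\subset S\times\mathbb A^1$. We assume the following.

* **(H1)** The bundle $\operatorname{Lie}J$ has a basis, which we fix. The scheme $J$ is embedded in a projective space by a symmetric line bundle, with zero section $(1:0:\dots:0)$.
* **(H2)** Above each point of $S(\overline{\mathbb Q})$, the generic fibre of $J$ is geometrically simple, and it has potentially good reduction at no root of $q_1$.

A prime denotes pullback by $t\mapsto2t$. Put $q(t)=q_1(t)q_1(2t)$, $U=\{q\ne0\}$ and $A=J\times_UJ'$. Let $L=\mathcal O(1)$ for the Segre embedding $A\subset\mathbb P\times U$. Let $B$ be the diagonal of the fibre $A_0=J_0\times J_0$ above $t=0$.

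Fix a number field $K$ of degree $D$ and a point $x\in S(K)$. We keep the same letters for the fibres above $x$. *Constants, explicit or implied, depend only on the family over $S$ unless we say otherwise.*

At a complex root of $q_1$ of largest modulus, $J'$ has good reduction. So $J$ and $J'$ are not isogenous over $\overline{\mathbb Q(t)}$. Over that field, the proper abelian subvarieties of $A$ are therefore

$$0,\qquad J\times0,\qquad0\times J'.\tag{2}$$

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value of $\mathbb Q$, and let $n_v=[K_v:\mathbb Q_v]/D$. Put

$$\ell_v=\log\max(1,|x|_v)+\epsilon_v,\qquad\ell=\sum_vn_v\ell_v.$$

Here $\epsilon_v=1$ if $v$ is archimedean or lies above a fixed finite set of primes, and $\epsilon_v=0$ otherwise. Thus $1\le\ell\le\operatorname{ht}(x)+O(1)$, where $\operatorname{ht}$ is the absolute logarithmic height. We give $\mathcal O(1)$ the Fubini–Study metric at archimedean places and the maximum metric at finite places.

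All our uniform local estimates have the same source. Read each point in a standard chart where its coordinates have absolute value at most $1$. The equations of $A$, its invariant vector fields, and the isomorphisms given by the theorem of the cube are finitely many polynomials over $\mathbb Q$ in such coordinates and in $x,t,1/q$. So are the Nullstellensatz identities saying that the Jacobian minors have no common zero, that the vector fields are independent, and that the isomorphisms are invertible. We put all primes dividing a denominator in the exceptional set. Above $t$, these data and their inverses are then bounded by $e^{O(\lambda_v(t))}$, where

$$\lambda_v(t)=\ell_v+\log^+|t|_v+\log^+|q(t)|_v^{-1}.\tag{3}$$

When $\lambda_v(t)=0$, there is no loss at all.

### 2.2. The growth of a section

A *domain* is a closed disc in $U(\mathbb C_v)$, based at its centre, or the region $\Omega$ of §2.4, based at $0$. Let $s$ be an analytic map from a domain to a projective space. We recall its Nevanlinna characteristic $T(s)\geq 0$.

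If $v$ is archimedean, then $T(s)=\int G\,s^*\omega$, where $G$ is the Green function with pole at the base point and $\omega$ is the Chern form of $\mathcal O(1)$. If $v$ is finite, write $s=(f_0:f_1:\cdots)$ with no common zero. Then $T(s)$ is the supremum of $\log\max_i|f_i|$ minus its value at the centre.

Suppose the base point is $0$. Let $r$ be the radius of the domain, defined in the archimedean case by $\log r=\lim_{t\to0}(G+\log|t|)$. Let $\varphi=\varphi_jt^j+\cdots$ be a section of $s^*\mathcal O(a)\otimes\mathcal O_{\mathbb P^1}(b)$ of norm at most $1$, with $a,b\geq0$. Jensen's formula, or the ultrametric Cauchy inequality, gives

$$\log\|\varphi_j\|\le aT(s)+bT(\mathrm{id})-j\log r.\tag{4}$$

**Lemma 1.** *On the group of analytic sections of $A$ over a domain, there is a nonnegative quadratic form $\widehat T$ with $|\widehat T-T|=O(\sup\lambda_v)$.*

*Proof.* On $A\times_UA$, the product of the pullbacks of $L$ by the sum and the difference is isomorphic to $L^2\boxtimes L^2$. This isomorphism changes norms by a factor $e^{O(\lambda_v)}$. By Jensen's formula,
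$$|T(s+s')+T(s-s')-2T(s)-2T(s')|=O(\sup\lambda_v).$$
Tate's limit $\widehat T(s)=\lim4^{-n}T(2^ns)$ has the required properties. ∎

### 2.3. Sections over small discs

**Lemma 2.** *There is a constant $c_1$ such that, for every $v$, the following hold over every disc $|t|\le r$ with $r<e^{-c_1\ell_v}$.*

1. *The group scheme $A[6]$ is constant.*
2. *Every point of $A_0(\mathbb C_v)$ lies on a section with $T=O(\ell_v)$.*
3. *For $z\in\mathbb C_v^g$ with $|z|\le1$, there is a section $a_z$ with $T=O(\ell_v)$ that agrees with $\exp(0,tz)$ modulo $t^2$.*

*Proof.* At a point of $A_0$, some Jacobian minor has absolute value at least $e^{-O(\ell_v)}$. By the implicit function theorem, $t$ and $2g$ of the affine coordinates parametrize a neighbourhood of the point by an open polydisc of radius $e^{-O(\ell_v)}$. On it all affine coordinates vary by less than $1$, so a section contained in it has $T=O(\ell_v)$. Sections that are affine linear in the parameters give (2) and (3). The same argument, applied to the étale scheme $A[6]$, gives (1). ∎

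An *$N$-covering* is a $J$-torsor $V$ over $U_1$, together with a morphism $\rho\colon V\to J$ such that $\rho(y+a)=\rho(y)+Na$, both defined over $K$. The $N$-coverings can be added and subtracted. Replacing $\rho$ by $n\rho$ makes $V$ an $nN$-covering, and we call this *enlarging $N$*.

Fix a constant $c_0$, and take $c_1\ge c_0$. We say that $V$ is *admissible* if, for every finite $v$, it has an analytic section over every disc $|t|\le r$ in $\mathbb C_v$ with $r<e^{-c_0\ell_v}$. A difference of admissible coverings is admissible.

To $V$ we attach the $A$-torsor $W=V\times_UV'$, the map $\rho\colon W\to A$, and the diagonal
$$Z\subset W_0=V_0\times V_0.$$
The variety $Z$ is a $B$-torsor defined over $K$. Over $\overline K$, the map $\rho\colon Z\to B$ is isomorphic to multiplication by $N$.

**Lemma 3.** *Let $V$ be admissible. Let $v$ be any place, $r<e^{-c_1\ell_v}$, $\varepsilon>0$ and $y\in Z(\mathbb C_v)$. Over $|t|\le r$, the torsor $W$ has sections $\nu_z$ through $y$, for $|z|\le1$, such that*
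$$T(\rho\nu_z)\le N^2(\varepsilon+O(\ell_v)).$$
*Their tangent vectors at $y$ are $\theta+(0,z)$, with $\theta$ independent of $z$.*

*Proof.* We first find a section $\nu$ with $\widehat T(\rho\nu)$ arbitrarily small. If $v$ is archimedean, take a section of the étale cover $\rho^{-1}(0)$.

If $v$ is finite, start with any section $\nu_1$, and choose $n\in\{2,3\}$ prime to $v$. The disc has no nontrivial $\mu_n$-torsor, because its Picard group is trivial and its units are $n$-th powers. Since $A[n]$ is constant, every section of $A$ is divisible by $n$. Write $\rho\nu_1=n^is_i$ and $n^i=Nb+b'$ with $0\le b'<N$. Then $\nu=\nu_1-bs_i$ satisfies
$$\widehat T(\rho\nu)=\widehat T(b's_i)\le N^2n^{-2i}\,\widehat T(\rho\nu_1),$$
which tends to $0$ as $i$ grows.

Now take a section $a$ through $y-\nu(0)$ from Lemma 2, put $\nu_z=\nu+a+a_z$, and apply Lemma 1. ∎

### 2.4. Sections over a large domain

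Fix an archimedean place $v_0$ and a real number $R\ge\ell_{v_0}$. With $\kappa=\deg q+1$, put
$$G(t)=R-\log|t|+\kappa^{-1}\log|q(t)|,\qquad\Omega=\{G\ge0\}.$$
Then $\Omega$ is a compact neighbourhood of $0$ in $U(\mathbb C)$, with Green function $G$. On it we have $\lambda_{v_0}=O(R)$ and $G\le R+\log^+|1/t|+O(\ell_{v_0})$. For this domain,

$$\log r=R+O(\ell_{v_0}),\qquad T(\mathrm{id})\le R+O(\ell_{v_0}).\tag{5}$$

**Lemma 4.** *Fix a constant $c$. Let $s$ be a section of $A$ over the union of the discs of radius $e^{-cR}$ centred in $\Omega$. Suppose that on each disc $s=\exp\varphi$, with $\varphi$ holomorphic and $|\varphi|\le b$. Then $\widehat T(s)\le b^2e^{O(R)}$ on $\Omega$.*

*Proof.* After increasing $c$, we have $\lambda_{v_0}=O(R)$ on the discs. There is a constant $c'$ such that $\exp\psi$ stays within distance $1/2$ of $(1:0:\dots:0)$ whenever $|\psi|\le e^{-c'R}$. Such a section has $\widehat T=O(R)$ on a disc.

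Apply this to $\psi=n\varphi/m$, with $m=1+\lfloor nbe^{c'R}\rfloor$. By Lemma 1, on each disc,
$$T(ns)\le(1+nb)^2e^{O(R)}.$$
Choose $e^{O(R)}$ of the discs, including the one centred at $0$, so that the concentric discs of half the radius cover $\Omega$. On $\Omega$, the function $G$ is at most $O(R)$ times the sum of their Green functions. So the same estimate for $T(ns)$ holds on $\Omega$. Divide by $n^2$ and let $n\to\infty$. ∎

**Proposition 5.** *There is a constant $c_2$ such that, in any list of more than $e^{c_2R}$ $N$-coverings, two have a difference $V$ with the following property.*

*There is $y_0\in Z(\mathbb C)$ such that, for all $w,z\in\mathbb C^g$ with $|w|,|z|\le e^{-c_2R}$, the torsor $W$ has a section $\nu_{w,z}$ over $\Omega$ with*
$$\nu_{w,z}(0)=y_0+\exp(w,w),\qquad\widehat T(\rho\nu_{w,z})\le N^2.$$
*Its tangent vector at $0$ is $\theta_w+(0,z)$, with $\theta_w$ independent of $z$.*

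We call such a covering *$R$-small*. Enlarging $N$ preserves this property.

*Proof.* The roots of $q_1$ have modulus at most $e^{O(R)}$. They lie at distance at least $e^{-O(R)}$ from each other and from $\Omega^+=\Omega\cup2\Omega$. Draw parallel half-lines from the roots, in a direction for which their mutual distances are at least $e^{-O(R)}$. In the $i$-th half-line, choose a segment $I_i$ on which $\lambda_{v_0}=O(R)$, such that the rest of the half-line is at distance at least $e^{-O(R)}$ from $\Omega^+$.

Let $\Lambda_i$ be the lattice of periods of $J$ along $I_i$. Its elements are holomorphic functions with values in $\mathbb C^g$. We claim that it has a basis bounded by $e^{O(R)}$ on a neighbourhood of $I_i$ of width $e^{-O(R)}$.

By (3), the flat metric on $J_t(\mathbb C)$ defined by our basis agrees with the Fubini–Study metric up to a factor $e^{O(R)}$. So this flat torus has volume at most $e^{O(R)}$. By the inverse function theorem, its injectivity radius is at least $e^{-O(R)}$. Minkowski's second theorem gives the required basis at one point of $I_i$.

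The Riemann form is the average of the Fubini–Study form under translations, so it also agrees with the flat metric up to $e^{O(R)}$. By the Schwarz lemma for the Siegel space, the logarithm of the Riemann norm of a period is Lipschitz for the metric $|dt|/\operatorname{dist}(t,\{q_1=0\})$. In this metric $I_i$ has length $O(R)$. This proves the claim.

The complement of the half-lines is simply connected. For each covering, choose a section $o$ of $\rho^{-1}(0)$ over it. Across the $i$-th half-line, $o$ jumps by $\exp\xi_i$, with $\xi_i\in\Lambda_i\otimes\mathbb Q/\mathbb Z$. The vector $(\xi_i)$ lies in a real torus of fixed dimension, and it is additive in the pair $(V,o)$. Let $c'$ be a large constant. By the box principle, if $c_2$ is large, two coverings in the list have a difference whose $\xi_i$ have representatives bounded by $e^{-c'R}$ near $I_i$.

For this difference, put
$$\varphi(t)=\sum_i\frac1{2\pi\sqrt{-1}}\int_{I_i}\frac{\xi_i(\zeta)\,d\zeta}{\zeta-t}.$$
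This function jumps by $\xi_i$ across $I_i$. Hence $\nu=o-\exp\varphi$ extends to a holomorphic section of $V$ near $\Omega^+$. By deforming the contours, we see that a branch of $\varphi$ extends to a disc of radius $e^{-O(R)}$ about any point of $\Omega^+$. There it is bounded by $e^{O(R)-c'R}$, with implied constants independent of $c'$. Finally put
$$\nu_{w,z}(t)=(\nu(t),\nu(2t))+\exp(w,w+tz).$$
Locally $\rho\nu_{w,z}=\exp\big(N(w-\varphi(t),\,w+tz-\varphi(2t))\big)$. Lemma 4 gives the result once $c'$ and $c_2$ are large enough. ∎

## 3. Jets along the diagonal

### 3.1. Leading coefficients

Take the closure of $A$ in $\mathbb P\times\mathbb P^1$, and let $\overline W$ be its normalization in the function field of $W$. It agrees with $W$ above $U$, and $\rho$ extends to a finite map $\overline W\to\mathbb P\times\mathbb P^1$. Define rational divisor classes
$$M=N^{-2}\rho^*\mathcal O(1,0),\qquad\Phi=\rho^*\mathcal O(0,1).$$
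They are nef, and $M+\eta\Phi$ is ample for every $\eta>0$. On a smooth geometric fibre, $M$ is numerically equivalent to $L$. In particular, the degrees of the fibres and of $Z$ do not depend on $N$.

Let $I$ be the ideal of $Z$ in $\overline W$. The normal bundle of $Z$ maps onto the trivial line bundle by $dt$. The kernel is the trivial bundle of vectors $(0,z)$.

A local section $F$ of $I^j$ has a leading form $F_j$, of degree $j$ on the normal bundle. If $\theta$ is a normal vector with $dt(\theta)=1$, then
$$z\longmapsto F_j(\theta+(0,z))\tag{6}$$
is a polynomial of degree at most $j$ that determines $F_j$. Its terms of top degree do not depend on $\theta$.

Consider the pairs $(j,\beta)$ with $\beta\in\mathbb N^g$ and $|\beta|\le j$. Order them by increasing $j$, then by decreasing $|\beta|$, then arbitrarily. Imposing successively that the coefficient of $z^\beta$ in (6) vanish filters $\mathcal O/I^a$ in $\binom{a+g}{g+1}$ steps, each with quotient $\mathcal O_Z$.

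### 3.2. An interpolation theorem

We use the following case of the zero estimate of Philippon (1986, Théorème 2.1). Let $\mathcal A$ be a complex abelian variety of dimension $m$ in a projective space, with addition locally given by forms of degree at most $a$ in each variable. Let $\Sigma\subset\mathcal A$ be a finite set containing $0$. Suppose that a form of degree $k$, nonzero on $\mathcal A$, vanishes to order greater than $mb$ at all sums of $m$ elements of $\Sigma$. Then some abelian subvariety $\mathcal A_1$ of codimension $e\ge1$ satisfies

$$\binom{b+e}{e}\cdot\#\big((\Sigma+\mathcal A_1)/\mathcal A_1\big)\cdot k^{m-e}\le(\deg\mathcal A)(ak)^m.\tag{7}$$

We apply it over $\overline{\mathbb Q(t)}$, which embeds in $\mathbb C$.

Write $\hat h$ for the Néron–Tate height over the function field $\overline{\mathbb Q}(t)$, on $J$ or on $A$. Let $E$ be the exceptional divisor of the blow-up $\widetilde W$ of $\overline W$ along $Z$.

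**Proposition 6.** *There are constants $d_0$ and $\eta,\sigma\in\mathbb Q$, with $0<\eta<\sigma<1$, such that at least one of the following holds whenever $N$ is large enough in terms of $x$.*

* *(i) The covering $V$ has a point $P$ of degree at most $d_0$ over $\overline{\mathbb Q}(t)$ with $\hat h(\rho P)\le N^2$.*
* *(ii) The class $M+\eta\Phi-\sigma E$ is ample on $\widetilde W$.*

*Proof.* **An auxiliary section.** Let $\tau>0$ be rational, and let $k$ be large and divisible. The space $H^0(\overline W,k(M+\frac\tau8\Phi))$ has dimension $\gg\tau k^{2g+1}$. By §3.1, vanishing to order $k\tau$ along $Z$ imposes $O(\tau^{g+1}k^{2g+1})$ linear conditions. Since $g\ge1$, we can fix a small constant $\tau<1$ such that a nonzero section $F$ satisfies these conditions.

Put $n_0=4g+1$. Choose a small rational constant $\sigma_1>0$ with $3n_0^2\sigma_1\le\tau/8$, and put $\eta=\sigma_1(1-\frac1{2n_0})$. We show that (i) holds if $M+\eta\Phi-\sigma_1E$ is negative on some curve.

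**Vertical curves.** Only the fibre above $0$ meets $E$. Over $\overline{\mathbb Q}[[t]]$, a section of $\rho^{-1}(0)$ through a point of $Z$ identifies $(W,Z,M)$ with $(A,B,L)$. On the blow-up of $A$ along $B$, the class $L-\sigma_1E$ is relatively ample for small $\sigma_1$, uniformly over $S$. So a negative curve is horizontal.

**Horizontal curves.** A point $P\in W(\overline{\mathbb Q(t)})$ defines a curve $C_P\subset\widetilde W$. Put
$$m(P)=\frac{M\cdot C_P}{\Phi\cdot C_P}\geq0,\qquad\mu(P)=\frac{E\cdot C_P}{\Phi\cdot C_P}.$$
The number $N^2m(P)$ is the Weil height of $\rho P$. So for large $N$ we have $|m(P)-N^{-2}\hat h(\rho P)|\le\sigma_1$ for all $P$.

The number $\mu(P)$ is the average, over the embeddings of the field of $P$ into the Puiseux series in $t$, of the valuation of $I$ at $P$. These valuations lie in $[0,1]$ because $t\in I$. Since $Z$ is stable under $(y_1,y_2,y_3)\mapsto y_1+y_2-y_3$, the valuation at $P_1+P_2-P_3$ is at least the least of the valuations at the $P_i$.

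Suppose that $m(P)+\eta<\sigma_1\mu(P)$. Then
$$\hat h(\rho P)\le2\sigma_1N^2,\qquad1-\mu(P)\le\frac1{2n_0}.$$
Let $\Sigma$ be the set of differences $P_i-P$, where $P_i$ runs over the conjugates of $P$. Let $Q$ be the sum of $P$ and of $2g$ elements of $\Sigma$. It is a signed sum of $n_0$ conjugates of $P$, so
$$m(Q)\le3n_0^2\sigma_1\le\tau/8,\qquad\mu(Q)\ge1/2.\tag{8}$$

**Vanishing at $Q$.** Let $j$ be the order of $F$ at $Q$ on the generic fibre. We claim that $j\gg k$, and we may assume $j<k\tau$. Take a nonzero coefficient of order $j$ of the Taylor series of $u\mapsto F(Q+\exp u)$. It is a rational section of $k(M+\frac\tau8\Phi)$ on the normalization of $C_Q$. It is regular above $U$. Above $0$, its valuation is at least $k\tau-j$ times that of $I$.

Let $\pi$ be a uniformizer at a point of $\mathbb P^1\setminus U$. For some constant $c$, multiplying the basic vector fields by $\pi^c$ makes them divisible by $\pi$ on the standard charts of the closure of $A$. The residue characteristic is zero. Hence $\exp u$ converges $\pi$-adically for $|u|\le|\pi|^c$, and $\rho Q+\exp(Nu)$ stays in one residue class of $\mathbb P$. The global section $F$ has $\pi$-adic norm at most $1$. By Cauchy's inequality, our coefficient has norm at most $|\pi|^{-cj}$.

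Counting zeros and poles and using (8), we get
$$(k\tau-j)/2-O(j)\le k\,(m(Q)+\tau/8)\le k\tau/4.$$
This proves the claim.

**Conclusion.** Translated by $-P$, the divisor of $F$ on the generic fibre is algebraically equivalent to $kL$. Adding a suitable effective divisor algebraically equivalent to $L$ gives a member of $|(k+1)L|$. For large $k$, it is cut out by a form of degree $k+1$.

By (7), the set $\Sigma$ has bounded image modulo a proper abelian subvariety. By (2), one of the two components of $P$ has a bounded number of conjugates. The height $\hat h(\rho P)\le N^2$ is the sum of the heights of the two components. This gives (i), after the substitution $t\mapsto t/2$ in the case of the second component.

If (i) fails, the class $M+\eta\Phi-\sigma_1E$ is therefore nef. Since $M+\eta\Phi-\varepsilon E$ is ample for small $\varepsilon>0$, statement (ii) holds with $\sigma=(\eta+\sigma_1)/2$. ∎

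### 3.3. Sections that are small near a point

For large and divisible $k$, put
$$\mathcal L=\rho^*\mathcal O(k/N^2,k\eta),\qquad\Gamma=H^0(Z,\mathcal L),\qquad d_k=\dim\Gamma=k^g\deg B/g!,$$
and give $\mathcal L$ the pulled-back metrics.

**Lemma 7.** *For each constant $\delta>0$ there is a constant $\delta_1>0$ with the following property. Let $y_0\in Z(\mathbb C)$, and let $f_1,\dots,f_{d_k}\in\Gamma\otimes_{v_0}\mathbb C$ have norm at most $1$ on $Z$. Suppose their norms are at most $e^{-k\delta R}$ at the points $y_0+\exp(w,w)$ with $|w|\le e^{-c_2R}$. Then, for large $k$ and any $y_1,\dots,y_{d_k}\in Z(\mathbb C)$,*
$$\log\|\det(f_a(y_b))\|\le kd_k\big(O(\ell_{v_0})-\delta_1R\big).$$

*Proof.* Identify $Z$ with $B$ so that $\rho=[N]$. Then $\mathcal L|_Z\simeq L^k$, isometrically for the canonical metrics. By Tate's limit argument, the canonical metric on $L|_B$ differs from ours by a factor $e^{O(\ell_{v_0})}$. So we may work with sections of $L^k$ and the Fubini–Study metric.

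Let $X_0$ be the largest homogeneous coordinate at $y_0$. As in Lemma 2, choose $g$ centred affine coordinates $u_i$ that parametrize a neighbourhood of $y_0$ by a polydisc of radius $e^{-cR}$. For a large constant $c\ge\delta$, this neighbourhood lies in the given set. Expand $f_a/X_0^k=\sum c_{a,\gamma}u^\gamma$. Cauchy's inequality gives
$$|c_{a,\gamma}|\le e^{O(k)-k\delta R+cR|\gamma|}.$$
Let $f_a^\flat$ be $X_0^k$ times the sum of the terms with $|\gamma|\le k\delta/(2c)$. It is a global section of $L^k$, of norm at most $e^{O(k)-k\delta R/2}$.

The sections $f_a-f_a^\flat$ lie in the subspace where all these Taylor coefficients vanish. The codimension $d'$ of this subspace is the number of such $\gamma$, so $d'\gg d_k$. Expand the determinant by multilinearity. Every nonzero term involves at least $d'$ of the $f_a^\flat$. The determinant therefore has norm at most $e^{O(kd_k)-d'k\delta R/2}$. ∎

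## 4. Bounds for Picard and Brauer groups

For a surface $Y$ over $K$, call a class in $\operatorname{Br}Y$ *unramified* if it extends to some proper model of $Y$ over $\mathcal O_K$. These classes form a group, since two models are dominated by a third. Write $\overline Y=Y\times_K\overline K$.

**Theorem 8.** *Let $X\to S$ be a smooth projective family of geometrically connected surfaces, with relatively ample class $H$. Suppose $S$ is a locally closed subscheme of a projective space over $\mathbb Q$. There is a constant $c$ such that the following holds for every number field $K$ and every $x\in S(K)$, with*
$$C_x=\exp\big(c\,[K:\mathbb Q]\,(1+\operatorname{ht}x)\big).$$

* *(a) The group $\operatorname{NS}(\overline X_x)$ is generated by classes $\gamma$ with $|\gamma\cdot H|\le C_x$ and $|\gamma\cdot\gamma|\le C_x$. Its discriminant has absolute value at most $C_x$.*
* *(b) The image in $\operatorname{Br}(\overline X_x)$ of the unramified classes of $\operatorname{Br}(X_x)$ has at most $C_x$ elements.*

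The family of smooth surfaces of degree $d$ in $\mathbb P^3$ gives (1).

### 4.1. An interpolation determinant

We keep the setting of §2 and §3.

**Proposition 9.** *There is a constant $c_3\ge1$ such that, for $R=c_3D\ell$, every admissible $R$-small covering satisfies statement (i) of Proposition 6.*

*Proof.* Note that $R\ge\ell_{v_0}$. Suppose (i) fails. Neither this nor the hypotheses change when we enlarge $N$, so we take $N$ large in terms of $x$ and $R$. Then (ii) holds. We now fix $V$ and $N$, and let $k$ tend to infinity through sufficiently divisible integers.

**The determinant.** Put $\mathcal E=H^0(\overline W,\mathcal L)$ and $\mathcal E'=H^0(\overline W,I^{k\sigma}\mathcal L)$. By (ii) and Serre vanishing on $\widetilde W$,
$$\mathcal E/\mathcal E'=H^0(\mathcal L/I^{k\sigma}\mathcal L).$$
Let $\mathcal I$ be the set of pairs $(j,\beta)$ with $j<k\sigma$. The filtration of §3.1 gives subspaces $\mathcal E_{j,\beta}\subset\mathcal E$ containing $\mathcal E'$, and leading coefficient maps
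$$\phi_{j,\beta}\colon\mathcal E_{j,\beta}\to\Gamma.$$
The kernel of each map is the next subspace. Each map is surjective, because $H^1(Z,\mathcal L)=0$. Thus $\mathcal E/\mathcal E'$ has dimension $n=d_k\,\#\mathcal I$, and
$$\det(\mathcal E/\mathcal E')\simeq(\det\Gamma)^{\otimes\#\mathcal I}.\tag{9}$$

Since $\rho$ is finite, $\mathcal E$ is spanned by products of monomials in the homogeneous coordinates with finitely many sections independent of $k$. Choose such products $F_1,\dots,F_n$ forming a basis of $\mathcal E/\mathcal E'$. Monomials have norm at most $1$. So, for the supremum norms, $\sum_vn_v\log^+\max_i\|F_i\|_v$ is bounded independently of $k$.

The points of $Z$ that $\rho$ maps to torsion points are Zariski dense. Choose $y_1,\dots,y_{d_k}$ among them, such that evaluation at these points is injective on $\Gamma\otimes\overline K$. Torsion points of $B$ have bounded height and $N$ is large, so each $y_b$ has height at most $k$ with respect to $\mathcal L$.

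Apply (9) to $F_1\wedge\dots\wedge F_n$ and evaluate at the $y_b$. We obtain a nonzero element $\Delta$ of the line $(\bigotimes_b\mathcal L_{y_b})^{\otimes\#\mathcal I}$, defined over some number field. Summing over the places $v'$ of that field, the product formula gives
$$\sum_{v'}n_{v'}\log\|\Delta\|_{v'}\ge-kn.\tag{10}$$

**Reduction to the graded pieces.** Let $v'$ lie above $v$. Give $(\mathcal E/\mathcal E')\otimes\mathbb C_v$ the quotient of the supremum norm. It has a basis adapted to the filtration and represented by sections of norm at most $1$, in which a vector of norm at most $1$ has coordinates at most $C$. For finite $v$, any $C>1$ will do. For archimedean $v$, we may take $C=2n$, by comparison with a Hermitian norm.

We compute $\Delta$ in this basis. Up to errors whose total contribution to (10) is $o(kn)$, the number $\log\|\Delta\|_{v'}$ is at most
$$\sum_{(j,\beta)\in\mathcal I}\ \sup\ \log\big\|\det\big((\phi_{j,\beta}F^{(a)})(y_b)\big)\big\|.\tag{11}$$
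The supremum is over $d_k$-tuples of sections $F^{(a)}\in\mathcal E_{j,\beta}\otimes\mathbb C_v$ of norm at most $1$.

**An estimate at every place.** Let $F$ be such a section, and let $y\in Z(\mathbb C_v)$. Along the section $\nu_z$ of Lemma 3, we have $F\circ\nu_z=F_j(\theta+(0,z))\,t^j+\cdots$. Apply (4), and then Cauchy's inequality in $z$. Letting $\varepsilon\to0$ and $r\to e^{-c_1\ell_v}$, we get
$$\log\|(\phi_{j,\beta}F)(y)\|_v\le O(k\ell_v).\tag{12}$$
So (11) is at most $O(kn\ell_v)$.

**The gain at $v_0$.** For large $N$, Lemma 1 gives $T(\rho\nu_{w,z})\le2N^2$. Apply (4) and (5) on $\Omega$, and then Cauchy's inequality on $|z|\le e^{-c_2R}$. For $y=y_0+\exp(w,w)$ with $|w|\le e^{-c_2R}$, we get
$$\log\|(\phi_{j,\beta}F)(y)\|_{v_0}\le O(k\ell_{v_0})-(j-k\eta-c_2|\beta|)R.\tag{13}$$
Put $\delta=(\sigma-\eta)/4$. The pairs with $j\ge k(\eta+2\delta)$ and $|\beta|\le k\delta/c_2$ form a proportion of $\mathcal I$ bounded below by a positive constant. For these pairs, $j-k\eta-c_2|\beta|\geq k\delta$. By (12) and (13), Lemma 7 applies to them after scaling by $e^{-O(k\ell_{v_0})}$. Above $v_0$, the sum (11) is therefore at most
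$$kn\big(O(\ell_{v_0})-\delta_2R\big)$$
for a constant $\delta_2>0$.

The places above $v_0$ have total weight $n_{v_0}\ge1/D$. Divide (10) by $kn$ and let $k\to\infty$. We obtain
$$-1\le O(\ell)-\delta_2R/D=O(\ell)-\delta_2c_3\ell.$$
The implied constant does not depend on $c_3$, so this is false for large $c_3$. ∎

### 4.2. Proof of Theorem 8

**Reduction to a pencil.** By noetherian induction, it suffices to treat a dense open subset of an integral $S$. We may also pass to a finite cover, since this changes $D$ and $1+\operatorname{ht}x$ by bounded factors. So any construction made at the geometric generic point may be assumed to exist over $S$, with $S$ affine.

Choose a Lefschetz pencil in a high multiple of $H$, whose smooth members have genus greater than $\max(1,h^{0,1})$. Take $0$ and $\infty$ to be regular values. Blowing up the base points gives a fibration $\widetilde X\to\mathbb P^1$ with a section $O$ and fibre class $\Phi$. Let $q_1$ cut out the critical values.

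Let $\mathcal P$ be the relative Jacobian over $U_1$, and put $J=\mathcal P/\operatorname{Pic}^0X$. There is an isogeny $\mathcal P\to J\times\operatorname{Alb}X$. There is also a homomorphism $\iota\colon J\to\mathcal P$ whose composite with the projection to $J$ is multiplication by a nonzero integer.

We can arrange (H1), because $\mathbb Q(S)[t,1/q_1]$ is a principal ideal domain. The monodromy on the vanishing cohomology is Zariski dense in the symplectic group, and the local monodromies are conjugate nontrivial transvections (Deligne 1974, §5). This gives (H2). It also shows that the vanishing cycles are nonzero, so all fibres of the pencil are irreducible.

Let $R=c_3D\ell$ and $m=\lfloor e^{c_2R}\rfloor$. Propositions 5 and 9 give the following statement.

> $(*)$ Among any $m+1$ admissible $N$-coverings, two have a difference with a point $P$ of degree at most $d_0$ over $\overline{\mathbb Q}(t)$ such that $\hat h(\rho P)\le N^2$.

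**Proof of (a).** Let $\Lambda$ be $J(\overline{\mathbb Q}(t))$ modulo torsion, with norm $|s|=\hat h(s)^{1/2}$. Since the fibres are irreducible, $\iota(s)$ defines a class $\gamma_s\in\operatorname{NS}(\widetilde X_{\overline K})$ orthogonal to $O$ and $\Phi$. By the Shioda–Tate theorem, the map $s\mapsto\gamma_s$ identifies $\Lambda\otimes\mathbb Q$ with $\langle O,\Phi\rangle^\perp\otimes\mathbb Q$. Moreover $-\gamma_s^2$ is the Néron–Tate height of $\iota(s)$ for twice the theta polarization (Shioda 1999). Hence $-\gamma_s^2=O(|s|^2)$.

The rank of $\Lambda$ is bounded, so the Galois group acts on it through a group of bounded order. After extending $K$ by a bounded degree, we may assume that $J(K(t))$ spans $\Lambda\otimes\mathbb Q$.

We claim that the elements of $\Lambda$ of norm at most $4d_0m$ span $\Lambda\otimes\mathbb R$. Suppose they span a proper subspace $\Lambda_0$. Choose $\vartheta=s/N$, with $s\in J(K(t))$, such that
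$$|\vartheta|\le3,\qquad\operatorname{dist}(\vartheta,\Lambda_0)\ge2.$$
For $0\le j\le m$, the trivial torsor with the map $\rho_j(y)=Ny-js$ is an admissible $N$-covering. By $(*)$, there are an integer $j$ with $1\le|j|\le m$, and a point $P$ of $J$ of degree $e\le d_0$, such that $|P-j\vartheta|\le1$. The sum $s'\in\Lambda$ of the conjugates of $P$ satisfies $|s'-ej\vartheta|\le e$. Therefore $|s'|\le4d_0m$ and $\operatorname{dist}(s',\Lambda_0)\ge e$. This contradiction proves the claim.

By the Hodge index theorem, each class $\mathsf h$ of positive square defines a positive definite form on the Néron–Severi space,
$$Q_{\mathsf h}(\gamma)=2(\gamma\cdot\mathsf h)^2/\mathsf h^2-\gamma^2.$$
On $\widetilde X$, the forms $Q_H$ and $Q_{O+2\Phi}$ agree up to a bounded factor, since the intersection numbers of these two classes are fixed. So $Q_H(\gamma_s)=O(|s|^2)$. Pushing forward to $X$ does not increase $Q_H$.

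It follows that $\operatorname{NS}(\overline X_x)\otimes\mathbb Q$ has a basis of integral classes with $Q_H=O(m^2)$. These classes, together with the classes in their fundamental parallelepiped, generate $\operatorname{NS}(\overline X_x)$. Hadamard's inequality bounds the discriminant by $O(m^{O(1)})$. Since $\log m=O(D\ell)$, this proves (a).

**Proof of (b).** We use the following fact. Let $\mathcal Y$ be a regular scheme, projective over a complete noetherian local ring with algebraically closed residue field. If its closed fibre is a curve, then
$$\operatorname{Br}\mathcal Y=0.\tag{14}$$
Indeed, every class comes from an Azumaya algebra by Gabber's theorem (Colliot-Thélène and Skorobogatov 2021, §4.2). The algebra splits on the closed fibre. The splitting lifts to all thickenings because coherent $H^2$ vanishes on a curve, and it algebraizes by formal GAGA (Grothendieck 1968, §3).

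By the Leray spectral sequence, a class $\alpha\in\operatorname{Br}X_x$ defines a $\mathcal P$-torsor over $U_1$. Hence it defines a $J$-torsor $V_\alpha$, of finite order and additive in $\alpha$.

*If $\alpha$ is unramified, then $V_\alpha$ is admissible.* As in Lemma 2, choose $c_0$ so that $\mathcal P[12]$ is constant on $|t|<e^{-c_0\ell_v}$. Let $v$ be finite and $r<e^{-c_0\ell_v}$. Take a finite extension of the completed maximal unramified extension of $K_v$, over which $\mathcal P_0[12]$ is split, and which contains an element $\varpi$ with $r<|\varpi|<e^{-c_0\ell_v}$. Let $\mathfrak o$ be its ring of integers and $\pi$ a uniformizer, and put $\mathfrak O=\mathfrak o[[t/\varpi]]$.

Our pencil gives a smooth curve over $\mathfrak O[1/\pi]$ whose Jacobian has constant $12$-torsion. By Raynaud's criterion (SGA 7, IX, 4.7) and Deligne and Mumford (1969), the curve has stable reduction at the generic point of $\pi=0$. On a regular base, a smooth curve over the complement of a normal crossings divisor extends to a stable curve as soon as it does so at the generic points of the divisor (de Jong and Oort 1997). So we get a stable curve over $\mathfrak O$. Its singularities have local equations $uu'=\pi^a$. Repeatedly blowing up the singular locus gives a regular scheme $\mathcal Y$, projective over $\mathfrak O$, whose closed fibre is a curve.

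By the valuative criterion, each discrete valuation ring of $\mathcal Y$ maps to the proper model carrying $\alpha$. So $\alpha$ extends over every point of codimension one of $\mathcal Y$. By purity (Česnavičius 2019) it extends to $\mathcal Y$, and by (14) it vanishes there. Hence $V_\alpha$ has a section over $\mathfrak O[1/\pi]$, and so over $|t|\le r$.

*If $V_\alpha$ has a point of degree at most $d_0$ over $\overline{\mathbb Q}(t)$, then a constant $e_0$ kills $\alpha$ in $\operatorname{Br}\overline X_x$.* Over that field, $d_0!$ kills $V_\alpha$. The torsor under $\operatorname{Alb}X$ defined by $\alpha$ is trivial over all completions of $\overline{\mathbb Q}(t)$, by (14). So it extends to a torsor of finite order over $\mathbb P^1_{\overline{\mathbb Q}}$, which is trivial because $\mathbb P^1$ is simply connected. The $\mathcal P$-torsor is therefore killed by a constant $e_0$. By Tsen's theorem, $\operatorname{Br}\overline X_x$ injects into $H^1(\overline{\mathbb Q}(t),\mathcal P)$, which proves the assertion.

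Now take any $m+1$ unramified classes. Their torsors underlie $N$-coverings for a common $N$. By $(*)$, two of the classes have images that differ by an element of $\operatorname{Br}(\overline X_x)[e_0]$. This group is a quotient of $H^2(\overline X_x,\mu_{e_0})$, so it has bounded order. The image of the unramified classes therefore has $O(m)$ elements. ∎

### 4.3. Elliptic curves over $\mathbb Q(t)$

**Corollary 10.** *For each $n$ there is a constant $c(n)$ with the following property. Let $a,b\in\mathbb Z[t]$ have degree at most $n$ and coefficients of absolute value at most $C$, where $C\ge2$. Suppose that $y^2=x^3+a(t)x+b(t)$ is an elliptic curve which is not constant over $\overline{\mathbb Q}(t)$. Then its group of $\overline{\mathbb Q}(t)$-points is generated by points of canonical height at most $C^{c(n)}$.*

*Proof.* Stratify the space of coefficients so that smooth projective models of the elliptic surfaces form a smooth family over each stratum. Apply Theorem 8(a) to each family.

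The Néron–Severi group surjects onto the Mordell–Weil group. Project a class $\gamma$ orthogonally away from the zero section $O$ and the fibre components. Up to normalization, the canonical height of the image of $\gamma$ is minus the square of this projection. That number is at most $Q_{O+e\Phi}(\gamma)$, for any fixed $e$ with $(O+e\Phi)^2>0$. This form agrees with $Q_H$ up to a bounded factor. ∎

## 5. Concluding remarks

### 5.1. Higher dimension

Theorem 8(a) extends to families of varieties of any dimension, with intersection numbers computed on a surface section $Y\subset X$. Indeed, the orthogonal projection $H^2(Y,\mathbb Q)\to H^2(X,\mathbb Q)$ is a morphism of Hodge structures, and its denominators are bounded in a family.

### 5.2. Relation to the Tate conjecture

Qin (2021) shows in a preprint that the Brauer group of a regular proper model has image of finite index in $\operatorname{Br}(\overline X)^{\operatorname{Gal}(\overline K/K)}$. Given that result, Theorem 8(b) implies that this last group is finite, and hence the Tate conjecture for divisors on $X$. We have not used Qin's result. Our uniform bound covers only the unramified classes, because we do not bound the index.

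### 5.3. The size of the bound

We have not worked out a numerical value of $c$. It comes from equations for the pencil and its Jacobian, Nullstellensatz identities, topological invariants of the family, and the zero estimate (7). The thresholds for $N$ and $k$ are not uniform, but they do not enter $c$.

The bound is exponential in $[K:\mathbb Q](1+\operatorname{ht}x)$, whereas the Masser–Wüstholz bounds for abelian varieties are polynomial in this quantity. The loss occurs in Proposition 5, where a gain of $R$ costs $e^{O(R)}$ boxes. Whether a polynomial bound holds for all surfaces remains open.
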